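\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newenvironment{pf}{\begin{proof}[\scshape Proof]}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\sfh}{\mathsf{h}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\ten}{\otimes}
\newcommand{\veps}{\varepsilon}

\title{Unitary $R$-matrices of subexponential growth}
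\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R(s)=1+O(s^{-1})$ be an irreducible solution of the quantum Yang--Baxter equation on a graded Hilbert space $V$ with finite--dimensional graded pieces. Assume that $R(s)$ is unitary for imaginary $s$, or Hermitian for real $s$. We prove that, unless $V$ grows exponentially, $R(s)$ is a scalar multiple of a tensor product of $R$--matrices of simple highest--weight modules over Yangians of finite and affine type, the affine Yangian of $\gl_1$ included. No symmetry is assumed. This is a converse to the constructions of Drinfeld, Maulik--Okounkov and Appel--Gautam--Wendlandt, and a counterpart for the Yang--Baxter equation of Kac's characterization of affine Lie algebras by their growth. The proof recovers the Dynkin diagram and the Yangian action from the first two coefficients of $\log R(s)$.
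\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Appel, Gautam and Wendlandt \cite{AGW} have shown that highest--weight representations of affine Yangians carry rational solutions of the quantum Yang--Baxter equation. Together with Drinfeld's solutions for finite type \cite{D1}, and those which Maulik and Okounkov obtain from instanton moduli spaces \cite{MO}, they form a family indexed by finite and affine Dynkin diagrams. Each construction starts from the diagram. It is therefore not clear whether these diagrams are dictated by the Yang--Baxter equation, or only by the methods used to solve it.

For Lie algebras the analogous question has a classical answer: Kac \cite{K1} found the affine algebras by imposing a growth condition. The goal of this paper is to show that a growth condition, together with unitarity, singles out the above $R$--matrices among all solutions which tend to $1$ at infinity.

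\subsection{}
The equation in question is
\begin{equation}\label{qybe}\tag{QYBE}
R_{12}(s_1)R_{13}(s_1+s_2)R_{23}(s_2)=R_{23}(s_2)R_{13}(s_1+s_2)R_{12}(s_1),
\end{equation}
where $R(s)$ acts on $V\ten V$. On infinite--dimensional spaces it has a great many solutions. Every quiver gives some \cite{MO}, as do symmetric quivers with potential \cite{COZZ}. In the trigonometric setting, $R$--matrices are available for very general structure functions \cite{Ne}.

Much less is known in the opposite direction. The theorem of Belavin and Drinfeld \cite{BD} concerns the classical equation for a given finite--dimensional simple Lie algebra. Drinfeld stated that a solution whose classical limit is the Casimir tensor of such an algebra divided by $s$ comes from its Yangian \cite{D1,D2}; see \cite{GWX} for the related uniqueness of the Yangian. For constant unitary solutions there are the classification of involutive ones up to equivalence \cite{LPW} and the program of \cite{GR}. We know of no earlier classification with a spectral parameter in which $V$ is infinite--dimensional and the Lie algebra is not given in advance.

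\subsection{}
Two difficulties arise in that setting.
\begin{enumerate}[label=(D\arabic*)]\itemsep3pt
\item The coefficient of $s^{-1}$ in $R(s)$ determines a Lie algebra $\g$. A priori, the higher coefficients may involve operators which have nothing to do with $\g$.
\item The Lie algebra $\g$ need not be a sum of Kac--Moody algebras. Already for affine Yangians it contains additional elements of imaginary weight, which appear in the tensor $\mathrm{Q}_z$ of \cite[Thm.~5.1]{AGW}. One must decide which such elements belong to an affine Yangian, and identify the solutions built on the others.
\end{enumerate}

\subsection{}
We resolve both and obtain Theorem \ref{s:main}: an irreducible unitary solution of subexponential growth is, up to a scalar, a tensor product of Yangian $R$--matrices of finite or affine type. The known exceptional features of affine Yangians come out of the proof. These are the second parameter in type $\mathsf{A}_n^{(1)}$, its absence in all other types, the modified relations in type $\mathsf{A}_1^{(1)}$, and the cubic structure function of the affine Yangian of $\gl_1$.

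\subsection{}
We use several ideas from the literature. The Lie algebra spanned by the matrix coefficients of a classical $r$--matrix, and its root decomposition, are studied in \cite[Ch.~5]{MO}. The relation between the second coefficient of $\log R(s)$ and the generators $J(x)$ is Drinfeld's \cite{D1}. Our simple root vectors are constructed as in \cite{Bo}, and the growth argument is in the spirit of \cite{K1,HS}. The operators $T(h)$ and their coproduct are modelled on \cite{GNW,GTLW,AGW}, and the passage from low modes to all modes on \cite{Lv,GNW}. Frobenius algebras are known to govern Virasoro--type brackets on Heisenberg algebras \cite{BN,Le}. In Section \ref{sec:heis} a truncated version of this structure is derived from \eqref{qybe}.

\subsection{}
We close with three comments on the scope of the theorem.
\begin{enumerate}[label=(C\arabic*)]\itemsep3pt
\item We do not determine which parameters and highest weights give unitary or Hermitian solutions. Examples of affine type are the $R$--matrices of \cite{MO} for a cyclic quiver with one--dimensional framing. They are Hermitian for the Poincar\'e pairing when the two torus weights are real and of opposite signs.
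\item The theorem says nothing about solutions of exponential growth, such as those attached to wild quivers.
\item Infinitely many tensor factors, and diagrams of infinite rank, must be allowed. The latter occur for Yang's solution $1+(1\,2)/s$ on $V=\C[x]$.
\end{enumerate}

\section{Main results}

In this section we fix the class of solutions, list the Yangians which occur, and state the classification. Statements are numbered by the subsection which contains them.

\subsection{Solutions}\label{s:sol}
Let $V=\bigoplus_{n\geqslant0}V(n)\neq0$ be an orthogonal direct sum of finite--dimensional Hilbert spaces. It has \emph{subexponential growth} if
\[
\limsup_{n\to\infty}\,(\dim V(n))^{1/n}\leqslant1.
\]
A \emph{solution} on $V$ is a formal series $R(s)=1+\sum_{k\geqslant1}R_ks^{-k}$ of degree--preserving operators on $V\ten V$ which satisfies \eqref{qybe}. The equation makes sense because the terms of a given total degree in $s_1,s_2$ form a rational function. We write
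\[
\log R(s)=\sum_{k\geqslant1}L_ks^{-k},\qquad r=L_1,\qquad \square x=x\ten1+1\ten x.
\]
The solution is \emph{unitary} if $L_k^*=(-1)^{k+1}L_k$ for all $k$, and \emph{Hermitian} if $L_k^*=L_k$ for all $k$. In either case we call it a \emph{$*$--solution}. It is \emph{irreducible} if every operator $m$ of degree zero such that $m\ten1$ and $1\ten m$ commute with $R(s)$ is a scalar.

\subsection{Structure functions}\label{s:list}
A \emph{tame datum} is a matrix $\varphi=(\varphi_{ij}(u))$ of rational functions from the following list. In the first three cases, $A=(a_{ij})$ is an indecomposable generalized Cartan matrix with symmetrizing integers $d_i$, and $b_{ij}=\hbar d_ia_{ij}$ for some $\hbar\neq0$.
\begin{enumerate}[label=(S\arabic*)]\itemsep3pt
\item\label{S1} $A$ is of finite type, or of affine type other than $\mathsf{A}_n^{(1)}$, and
\[
\varphi_{ij}(u)=\frac{u+b_{ij}/2}{u-b_{ij}/2}.
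\]
An infinite matrix is said to be of finite type if all its finite principal submatrices are.
\item\label{S2} $A$ is of type $\mathsf{A}_n^{(1)}$ with $n\geqslant2$. The $\varphi_{ij}$ are as in \ref{S1}, except that $u$ is replaced by $u\mp\veps$ when $j=i\pm1$, for some $\veps\in\C$.
\item\label{S3} $A$ is of type $\mathsf{A}_1^{(1)}$, the $\varphi_{ii}$ are as in \ref{S1}, and
\[
\varphi_{01}(u)=\varphi_{10}(u)=\frac{(u-\veps_1)(u-\veps_2)}{(u+\veps_1)(u+\veps_2)},\qquad \veps_1+\veps_2=\hbar.
\]
\item\label{S4} There is a single vertex, and
\[
\varphi(u)=\prod_{a=1}^3\frac{u+\veps_a}{u-\veps_a},\qquad\veps_1+\veps_2+\veps_3=0.
\]
\end{enumerate}
These are the structure functions of, respectively, Drinfeld's Yangians \cite{D3}, Guay's two--parameter affine Yangians \cite{Gu}, the affine Yangian of $\mathfrak{sl}_2$ \cite{BT,Ko}, and the affine Yangian of $\gl_1$ \cite{MO,SV,Ts}.

\subsection{Highest--weight modules and their $R$--matrices}\label{s:hw}
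Given $\varphi$, consider generators $x^\pm_{i,n}$ and $\xi_{i,n}$, $n\geqslant0$. Put $\xi_i(u)=1+\sum_n\xi_{i,n}u^{-n-1}$, let $\sigma$ be the shift $x^\pm_{j,n}\mapsto x^\pm_{j,n+1}$, and impose the relations
\begin{equation}\label{rel}
\begin{gathered}
[\xi_{i,m},\xi_{j,n}]=0,\qquad[x^+_{i,m},x^-_{j,n}]=\delta_{ij}\xi_{i,m+n},\\
\xi_i(u)\,x^\pm_{j,n}\,\xi_i(u)^{-1}=\varphi_{ij}(u-\sigma)^{\pm1}x^\pm_{j,n}.
\end{gathered}
\end{equation}
Our $\xi_{i,n}$ and $x^-_{i,n}$ are $\hbar$ times those of \cite{AGW}. The Yangian is obtained by adding the usual quadratic and Serre relations. For a tuple $\psi=(\psi_i(u))$ of series with constant term $1$, let $L(\varphi,\psi)$ be the simple module for \eqref{rel} generated by a vector $v$ with $x^+_{i,n}v=0$ and $\xi_i(u)v=\psi_i(u)v$.

The standard coproduct is expressed through the following operators on this module. In types \ref{S1}--\ref{S3}, the $x^\pm_{i,0}$ generate an action of the derived Kac--Moody algebra of $A$. We set
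\[
\sfh_i=\xi_{i,0},\qquad\sfT_i=\xi_{i,1}-\tfrac12\xi_{i,0}^2,\qquad\sfr^-=\sum_{\beta>0}\Omega_\beta,
\]
where $\Omega_\beta$ is the canonical tensor of weight $(-\beta,\beta)$ for the invariant form with $(x^+_{i,0},x^-_{i,0})=1$.

In type \ref{S4}, we require the scalar $\xi_0$ to be nonzero. Let $\sfh$ and $\sfT$ be the operators which kill $v$ and satisfy $[\sfh,x^\pm_n]=\pm x^\pm_n$ and $[\sfT,x^\pm_n]=\pm x^\pm_{n+1}$. The elements $a_{\pm n}=(\ad x_1^\pm)^{n-1}x_0^\pm$, $n\geqslant1$, generate a Heisenberg algebra, and we set
\[
\sfr^-=\sum_{n\geqslant1,\ a_n\neq0}\frac{n\xi_0}{[a_n,a_{-n}]}\,a_{-n}\ten a_n.
\]
For the modules which occur below, these facts are reproved along the way.

An \emph{$R$--matrix of $L(\varphi,\psi)$} is a series $\sfR(s)$ which fixes $v\ten v$, commutes with all $\square x^\pm_{i,0}$, and satisfies
\begin{equation}\label{inter}
\sfR(s)\big(\square\sfT_i+s\,\sfh_i\ten1+[\sfh_i\ten1,\sfr^-]\big)=\big(\square\sfT_i+s\,\sfh_i\ten1+[1\ten\sfh_i,\sfr^-_{21}]\big)\sfR(s)
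\end{equation}
for all $i$. In other words, it intertwines the shifted standard coproduct and its opposite.

Type \ref{S4} includes the case $\varphi=1$. The simplest $R$--matrix of that kind is the second quantization of the operator $(s+\xi_0\,(1\,2))/(s+\xi_0)$ on $\C\oplus\C$.

\subsection{The classification}\label{s:main}

\begin{thm}
Let $R(s)$ be an irreducible unitary or Hermitian solution on a space $V$ of subexponential growth. Then there are a finite or countable family of tame data $\varphi^c$, rational highest weights $\psi^c$, and a scalar series $f(s)$ with the following properties.
\begin{enumerate}\itemsep3pt
\item Each $V_c=L(\varphi^c,\psi^c)$ is a module over the Yangian of $\varphi^c$. It has a unique $R$--matrix $\sfR_c(s)$, whose entries are rational in $s$.
\item There is an isomorphism $V\cong\bigotimes_cV_c$ under which
\[
R(s)=f(s)\bigotimes_c\sfR_c(s).
\]
The tensor product is restricted with respect to the highest--weight vectors.
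\end{enumerate}
\end{thm}

By uniqueness, $\sfR_c(s)$ is the normalization of Drinfeld's $R$--matrix when $A$ is a Cartan matrix of finite type and finite rank. It is the rational $R$--matrix of \cite[Thm.~2.3]{AGW} for all the affine Yangians treated there.

\begin{cor}
After division by a scalar series, every solution as in the theorem is rational and satisfies $R_{21}(-s)R(s)=1$.
\end{cor}

\subsection{Method of proof}
The Yangian is built inside $\operatorname{End}(V)$, so no existence theorem for $R$--matrices or coproducts is needed. The matrix coefficients of $L_1$ span a Lie algebra $\g$, and those of $L_2$ provide operators $J$ whose coproduct is known. We first show that $\g$ and these operators already act irreducibly on $V$. The growth condition then restricts $\g$ to a sum of finite, affine and Heisenberg parts.

Relations are proved as follows. We compute a few extreme components of the coproduct of the expression in question. Since $R(\infty)=1$, they often force the expression to be primitive, hence a symmetry of $R(s)$. The symmetries of a given weight are known, and this determines the expression up to a few constants. These constants are the parameters in Section \ref{s:list}.

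\subsection{Outline of the paper}
Section \ref{sec:sym} describes $\g$ and its roots, and Section \ref{sec:lift} proves the irreducibility statement. Neither uses the growth condition, which enters in Section \ref{sec:growth}. In Section \ref{sec:curr} we construct the currents of the Kac--Moody parts, and in Section \ref{sec:heis} we decompose the Heisenberg part. The relations \eqref{rel} are established in Section \ref{sec:rel}, and the proof is completed in Section \ref{sec:end}.

\section{The Lie algebra of symmetries}\label{sec:sym}

From now on, $R=R(s)$ is an irreducible $*$--solution on $V$. Note that $R_{21}(s)$ is one as well.

\subsection{Conventions}
Let $E(V)$ be the span of the homogeneous operators on $V$. A \emph{matrix coefficient} is a linear combination $\omega$ of functionals $x\mapsto\langle w',xw\rangle$. The \emph{right legs} of $X\in E(V\ten V)$ are the operators $(\omega\ten1)X$, and the \emph{left legs} are the $(1\ten\omega)X$.

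The \emph{closure} of a subalgebra of $E(V)$ consists of the operators which agree with some element of it on any given finite--dimensional subspace. It is an algebra with the same commutant and the same invariant subspaces. All infinite sums of operators below are finite on each vector.

Put $s_2=s$ and $s_1=z-s$ in \eqref{qybe}, expand in $z^{-1}$, and take logarithms. This gives
\begin{equation}\label{log}
R_{23}(s)\log\big(R_{13}(z)R_{12}(z-s)\big)=\log\big(R_{12}(z-s)R_{13}(z)\big)R_{23}(s).
\end{equation}

\subsection{Symmetries and weights}\label{s:wts}
A \emph{symmetry} is an element $p\in E(V)$ such that $\square p$ commutes with $R$. The symmetries form a $*$--stable Lie algebra $\fp$, which contains $1$ and the degree operator $N$. By the coefficient of $z^{-1}$ in \eqref{log}, for $R$ and for $R_{21}$, all legs of $r$ are symmetries.

Fix a maximal commutative $*$--stable subspace $\ft\subset\fp$ containing $1$ and $N$. Then $V$ is an orthogonal sum of finite--dimensional weight spaces $V_\mu$, $\mu\in\ft^*$. Let $P\subset\ft^*$ be the group generated by the weights. We write $\fp_\beta$ for the space of symmetries of weight $\beta\in P$. By maximality, $\fp_0=\ft$.

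Since $P$ is torsion--free, it has a total order, compatible with addition, in which the elements of negative degree $\beta(N)$ are positive. Only finitely many weights of $V$ lie above a given one. Let $\varpi$ be the highest weight.

\begin{lem}
If $p\in E(V)$ is nonzero and has nonzero weight or nonzero degree, then $[p,p^*]\neq0$.
\end{lem}

\begin{pf}
Replacing $p$ by $p^*$, we may assume that $p$ is locally nilpotent. Suppose that $p$ is normal and $p^{k+1}w=0$ with $k\geqslant1$. Then $p^*p^kw=0$, so $p^kw=0$. Hence $p=0$.
\end{pf}

\subsection{Roots}\label{s:roots}
Write $r=\sum_\beta r_{-\beta,\beta}$, according to the weights of the two tensor factors. The legs of $r_{0,0}$ lie in $\ft$. Thus $r_{0,0}$ acts on $V_\mu\ten V_\nu$ by a real scalar $(\mu|\nu)$, and this extends to a biadditive form on $P$. Define $t_\beta\in\ft$ by $\nu(t_\beta)=(\beta|\nu)$, and let $\h$ be the span of all $t_\beta$. We call $\beta$ a \emph{root} if $\fp_\beta\neq0$ and $t_\beta\neq0$. The elements of $\fp_\beta$ are then called \emph{root vectors}.

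\begin{prop}
Let $\beta\neq0$. If $\fp_\beta\neq0$, then $(\beta|\mu)=(\mu|\beta)$ for all $\mu$. If $\beta$ is not a root, then $r_{-\beta,\beta}=0$. If $\beta$ is a root, then the following hold.
\begin{enumerate}
\item For $p\in\fp_\beta$ and $q\in\fp_{-\beta}$, we have $[p,q]=(p,q)t_\beta$ for a scalar $(p,q)$. The Hermitian form $(p,p^*)$ on $\fp_\beta$ is definite.
\item If $\mu$ is a weight of $V$ and $(\beta|\mu)\neq0$, then $\dim\fp_\beta\leqslant\dim V_{\mu+\beta}+\dim V_{\mu-\beta}$.
\item $r_{-\beta,\beta}$ is the canonical tensor of the pairing $(\ ,\ )$.
\end{enumerate}
\end{prop}

\begin{pf}
Let $p\in\fp_\beta$ and $q\in\fp_{-\beta}$. The component of weight $(0,\beta)$ of $[\square p,r]=0$, and that of weight $(-\beta,0)$ of $[\square q,r]=0$, read
\begin{equation}\label{inv}
\begin{aligned}
[p\ten1,r_{-\beta,\beta}]&=(\mu|\beta)\,1\ten p&&\text{on }V_\mu\ten V,\\
[r_{-\beta,\beta},1\ten q]&=(\beta|\nu)\,q\ten1&&\text{on }V\ten V_\nu.
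\end{aligned}
\end{equation}
Computing $[[p\ten1,r_{-\beta,\beta}],1\ten q]$ in two ways, we get
\[
(\mu|\beta)\,\nu([p,q])=(\beta|\nu)\,\mu([p,q]).
\]
Take $q=p^*\neq0$ and, by Lemma \ref{s:wts}, a weight $\nu$ with $\nu([p,p^*])\neq0$. The identity for the pairs $(\nu,\nu)$, $(\mu,\nu)$ and $(\nu,\mu)$ gives $(\mu|\beta)=(\beta|\mu)$.

If $t_\beta=0$, then by \eqref{inv} every left leg $q$ of $r_{-\beta,\beta}$ commutes with $q^*$, and so vanishes.

If $t_\beta\neq0$, the same identity and Lemma \ref{s:wts} give (1). For $0\neq w\in V_\mu$, we have
\[
\|p^*w\|^2-\|pw\|^2=(p,p^*)(\beta|\mu)\|w\|^2.
\]
Thus the real--linear map $p\mapsto(pw,p^*w)$ is injective, which proves (2). Part (3) now follows from \eqref{inv}.
\end{pf}

Let $\g$ be the span of all legs of $r$. It is the sum of the root spaces and a subspace of $\ft$. Since $[\square p,r]=0$ for $p\in\fp$, the space $\g$ is an ideal of $\fp$. For the same reason, $([x,y],z)=(x,[y,z])$ for root vectors whose weights add up to zero.

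\subsection{Simple root vectors}\label{s:simple}
For each positive root $\beta$, choose an orthogonal basis of the orthogonal complement in $\fp_\beta$ of all brackets of positive root vectors. Let $\{e_i\}$ be the union of these bases and $\alpha_i$ the weight of $e_i$. Normalize so that $f_i=\pm e_i^*$ satisfies $(e_i,f_i)=1$.

\begin{lem}
\leavevmode
\begin{enumerate}
\item $e_i$ commutes with $\fp_{-\gamma}$ for every root $0<\gamma<\alpha_i$, and $[e_i,f_j]=\delta_{ij}t_{\alpha_i}$.
\item Every positive root vector is a Lie polynomial in the $e_i$.
\end{enumerate}
\end{lem}

\begin{pf}
For $y\in\fp_{-\gamma}$, the bracket $[e_i,y]$ lies in $\g$ and has positive weight. By invariance it pairs trivially with all root vectors, so it is zero. This and its adjoint give (1).

For a positive root $\beta$, let $\mu_\beta$ be the highest weight of $V$ with $(\beta|\mu_\beta)\neq0$. Let $0\neq q\in\fp_{-\beta}$, and let $\nu$ be the highest weight with $qV_\nu\neq0$. Then $q^*V_\mu=0$ for $\mu\geqslant\nu$. So $[q^*,q]$ vanishes above $\nu$ but not on $V_\nu$, and $\nu=\mu_\beta$. Hence $\mu_\beta-\beta$ is the highest weight in the image of $q$, whatever $q$ is.

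Suppose that $q=[q',q'']$, with negative root vectors of weights $-\beta'$ and $-\beta''$. Then $q'q''$ or $q''q'$ has the weight $\mu_\beta-\beta$ in its image. Therefore $\mu_{\beta'}-\beta'$ and $\mu_{\beta''}-\beta''$ are at least $\mu_\beta-\beta$. Only finitely many positive roots satisfy this inequality, and (2) follows by induction on this finite ordered set.
\end{pf}

\section{Lifts}\label{sec:lift}

In this section we show that the irreducibility of $R$ is detected by $L_1$ and $L_2$.

\subsection{Definition}
An operator $J\in E(V)$ is a \emph{lift} of $x\in\fp$ if
\begin{equation}\label{lift}
R(s)\big(\square J+s\,x\ten1+\tfrac12[x\ten1,r]\big)=\big(\square J+s\,x\ten1-\tfrac12[x\ten1,r]\big)R(s).
\end{equation}
This condition is linear in $(x,J)$. The lifts of a scalar are exactly the symmetries. If $J$ lifts $x$ and $p\in\fp$, then $[J,p]$ lifts $[x,p]$.

The coefficient of $z^{-2}$ in the logarithm on the left of \eqref{log} is
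\[
(L_2)_{12}+(L_2)_{13}+s\,r_{12}+\tfrac12[r_{13},r_{12}],
\]
and on the right the last sign is reversed. Moreover, $[r_{13},r_{12}]=[r_{12},r_{23}]$, because left legs of $r$ are symmetries. Thus $(\omega\ten1)L_2$ is a lift of $(\omega\ten1)r$.

Taking $\omega=\langle w,\cdot\,w\rangle$ with a unit vector $w\in V_\mu$, we see that $t_\mu$ has a lift $J$ of weight zero with $J^*=\pm J$. We write $J(h)$ for any lift of weight zero of $h\in\h$. It is unique modulo $\ft$. A root vector $x$ of weight $\beta$ has the lift $[J(h),x]/\beta(h)$, for any $h$ with $\beta(h)\neq0$.

\subsection{Solutions with trivial classical limit}\label{s:triv}

\begin{lem}
If all right legs of $r$ are scalars, then $\dim V=1$.
\end{lem}

\begin{pf}
By irreducibility, it suffices to show that $R$ is a scalar. Suppose not. After dividing by a scalar series, the first nonzero $L_k$ is not a scalar. Replacing $R$ by $R_{21}$ if necessary, $L_k$ has a right leg which is not a scalar. If $k=1$, we then have $r=1\ten a$, so that $[r_{12},r_{13}]=0$.

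In all cases, commutators do not contribute to the coefficients of $z^{-k}$ and $z^{-k-1}$ in \eqref{log}. With $x=(\omega\ten1)L_k$ and $J=(\omega\ten1)L_{k+1}$, these coefficients say that $R$ commutes with $\square x$ and with $\square J+ks\,x\ten1$. The coefficient of $s^{1-k}$ gives $[x\ten1,L_k]=0$, whence $[1\ten x,L_k]=0$. So the right legs of $L_k$ commute with each other. They form a graded $*$--stable space. By Lemma \ref{s:wts} they have degree zero, and they are simultaneously diagonalizable.

Since $[x\ten1,L_k]=0$ for all right legs $x$, some non--scalar $x$ comes from $\omega=\langle w',\cdot\,w\rangle$, with $w,w'$ in the same joint eigenspace. Then $[\square x,L_{k+1}]=0$ gives $[x,J]=0$. The component $R^{(b)}$ of $R$ in the $b$--eigenspace of $\ad(x\ten1)$ therefore satisfies $(ksb+\ad\square J)R^{(b)}=0$. It vanishes for $b\neq0$. Thus $x\ten1$ and $1\ten x$ commute with $R$, contradicting irreducibility.
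\end{pf}

\subsection{Irreducibility}\label{s:irr}
Let $Y$ be the smallest unital algebra which contains $\h$ and the root vectors, and is stable under all $\ad J(h)$. It is graded and $*$--stable.

\begin{prop}
The $Y$--module $V$ has no proper nonzero graded submodule. In particular, a homogeneous operator commuting with $Y$ is a scalar.
\end{prop}

\begin{pf}
Let $\cN$ be the commutant of $Y\ten Y$ in $E(V\ten V)$. For $n\in\cN$, write $RnR^{-1}=\sum_k\theta_k(n)s^{-k}$. We claim that $\theta_k(\cN)\subset\cN$.

The derivation $D=\ad\square J(h)$ preserves $\cN$, and \eqref{lift} gives
\begin{equation}\label{theta}
[h\ten1,\theta_{k+1}(n)]+D\theta_k(n)-\tfrac12\big[[h\ten1,r],\theta_k(n)\big]=\theta_k(Dn).
\end{equation}
Assume that $\theta_k(\cN)$ commutes with $\h\ten1$, as it does for $k=0$. It also commutes with $\square x$ when $x$ lies in $\h$ or is a root vector. Roots do not vanish on $\h$, so it commutes with $x\ten1$ and $1\ten x$ separately. The third term of \eqref{theta} is then zero. Further, $D\theta_k(n)-\theta_k(Dn)$ commutes with the diagonalizable operator $h\ten1$. Hence
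\[
[h\ten1,\theta_{k+1}(n)]=0\qquad\text{and}\qquad D\theta_k=\theta_kD.
\]
The first equation continues the induction. By the second, the set of $y$ for which $y\ten1$ and $1\ten y$ commute with $\theta_k(\cN)$ is stable under $\ad J(h)$. So it contains $Y$, and the claim follows.

Taking logarithms, each $\ad L_k$ is a derivation of $\cN$. Now $V$ is an orthogonal sum of graded--simple $Y$--modules. Let $\pi$ be the projection onto the sum of those which are isomorphic, up to a shift, to a given one $U$. Then $\pi\ten1$ and $1\ten\pi$ are central idempotents of $\cN$, and are killed by every derivation. By irreducibility $\pi=1$. Thus $V=U\ten M$ for a graded Hilbert space $M$, and $\cN=E(M\ten M)$ by Schur's lemma.

Fix a homogeneous unit vector $w\in M\ten M$, and let $L_k'\in E(U\ten U)$ be the diagonal matrix element of $L_k$ at $w$. The brackets of $L_k$ with the rank one operators in $\cN$ lie in $\cN$, so $L_k''=L_k-L_k'$ lies in $\cN$. Hence $R=R'\ten S$, where $R'$ acts on $U\ten U$ and $S=\exp\sum L_k''s^{-k}$ acts on $M\ten M$.

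The two sides of \eqref{qybe} for $S$ then agree up to a scalar series with constant term $1$. They have the same determinant on each graded piece, so this scalar is $1$. Therefore $S$ is an irreducible $*$--solution. The right legs of $r$ lie in $Y$, so those of $L_1''$ are scalars. Lemma \ref{s:triv} gives $\dim M=1$.
\end{pf}

It follows that any two weights of $V$ differ by a sum of roots. By Proposition \ref{s:roots}, the form $(\ |\ )$ is symmetric and $r_{21}=r$. Moreover, $\h$ is spanned by $t_\varpi$ and the $t_{\alpha_i}$.

\section{The growth condition}\label{sec:growth}

From now on, $V$ has subexponential growth. We put $b_{ij}=(\alpha_i|\alpha_j)$.

\subsection{Contragredient Lie algebras}\label{s:contra}
For a finite, real, symmetric matrix $B$, let $\g(B)$ be the Lie algebra of \cite[Ch.~1]{K2}. We call $B$ \emph{slow} if $\dim\g(B)_{k\beta}$ grows subexponentially in $k$ whenever $(\beta|\beta)\neq0$.

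\begin{lem}
\leavevmode
\begin{enumerate}
\item Suppose that nonzero elements $e_i,f_i$ of a Lie algebra satisfy
\[
[e_i,f_j]=\delta_{ij}h_i,\qquad[h_i,e_j]=b_{ij}e_j,\qquad[h_i,f_j]=-b_{ij}f_j.
\]
If $(\beta|\beta)\neq0$, then the Lie monomials of multidegree $\beta$ in the $e_i$ span a space of dimension at least $\dim\g(B)_\beta$.
\item If $B$ is slow and indecomposable, then either $B=(0)$, or $(2b_{ij}/b_{ii})$ is a generalized Cartan matrix of finite or affine type.
\end{enumerate}
\end{lem}

\begin{pf}
Let $x$ and $y$ be Lie polynomials of multidegree $\beta=\sum k_i\alpha_i$ in the $e_i$ and in the $f_i$, respectively. The given relations reduce $[x,y]$ to a combination of the $h_i$. By \cite[Thm.~2.2]{K2}, this is $(x,y)\sum k_ih_i$, with the pairing taken in $\g(B)$. Since $(\beta|\beta)\neq0$, we have $\sum k_ih_i\neq0$. So if $x$ vanishes in the given algebra, it vanishes in $\g(B)$. This proves (1).

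Let $i\neq j$ and $b_{ij}\neq0$. Suppose that $b_{ij}+kb_{ii}/2\neq0$ for all integers $k\geqslant1$. Then $(\ad e_i)^ke_j\neq0$ in $\g(B)$, so $\gamma_k=\alpha_j+k\alpha_i$ is a root for all $k$. For large $k$, the entries of the Gram matrix $B'$ of $\gamma_k,\gamma_{k+2}$ are nonzero and of one sign. The equation $2(\rho|\beta)=(\beta|\beta)$ for $B'$ reads
\[
k_1(k_1-1)b'_{11}+2k_1k_2b'_{12}+k_2(k_2-1)b'_{22}=0,
\]
and has no solution in nonnegative integers with $k_1+k_2\geqslant2$. By \cite[Prop.~9.11]{K2}, relations can only occur in degrees which satisfy this equation. So the positive part of $\g(B')$ is free. As $2\alpha_i$ is not a root, part (1) applies to the root vectors of $\g(B)$ for $\pm\gamma_k$ and $\pm\gamma_{k+2}$. It gives exponential growth along the multiples of $\gamma_k+\gamma_{k+2}$, a contradiction. Hence $(2b_{ij}/b_{ii})$ is a generalized Cartan matrix, unless $B=(0)$.

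If it is indefinite, there is a positive imaginary root $\beta$ with $(\beta|\beta)\neq0$, and all its multiples are roots \cite[Thm.~5.6, Prop.~5.5]{K2}. The Lie algebra $\bigoplus_{k\geqslant1}\g(B)_{k\beta}$ is free \cite[Cor.~11.12]{K2}. Being infinite--dimensional, it has at least two generators, and so grows exponentially.
\end{pf}

\subsection{The structure of $\g$}\label{s:g}
Join $i\neq j$ by an edge if $b_{ij}\neq0$. Call a vertex, and its connected component, \emph{real} if $b_{ii}\neq0$. For a real component $c$, let $\fk_c$ be the Lie algebra generated by the $e_i,f_i$ with $i\in c$. Let $\fa$ be the span of the $e_i,f_i$ with $b_{ii}=0$.

\begin{prop}
\leavevmode
\begin{enumerate}
\item Vertices which are not real are isolated. On a real component, $b_{ij}=\hbar d_ia_{ij}$ with $A$ of finite or affine type.
\item $\fk_c$ is the derived Kac--Moody algebra of $A$, and the $\alpha_i$, $i\in c$, are linearly independent on $\h$.
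\item The spaces $\fk_c$ and $\fa$ commute with each other, and their sum contains all root vectors. Moreover, $[\fa,\fa]\subset\C$.
\item If $(\gamma|\alpha_i)\neq0$ for some $i\in c$, then $\fp_\gamma\subset\fk_c$ and $\dim\fp_\gamma\leqslant1$.
\end{enumerate}
\end{prop}

\begin{pf}
By Proposition \ref{s:roots}(2) and Lemma \ref{s:contra}(1), every finite principal submatrix of $(b_{ij})$ is slow. An affine matrix is not a proper principal submatrix of an indecomposable matrix of finite or affine type. So (1) follows from Lemma \ref{s:contra}(2).

Let $i\neq j$, and put $a_{ij}=0$ if $b_{ij}=0$. The element $(\ad e_i)^{1-a_{ij}}e_j$ commutes with $f_i$ and $f_j$, hence with its adjoint. By Lemma \ref{s:wts} it is zero. If $\beta$ is orthogonal to all roots, then $t_\beta$ commutes with $Y$ and is a scalar. With Lemma \ref{s:simple}, this proves (3).

It also shows that $\fk_c$ is a quotient of the derived Kac--Moody algebra \cite[Thm.~9.11]{K2}. Real root vectors survive in $\fk_c$ by Lemma \ref{s:contra}(1). In the affine case, some element of weight $\delta$ has a nonzero bracket with some $f_i$, so it survives too. It lies in $\g$, and therefore $t_\delta\neq0$. Thus the $t_{\alpha_i}$ are linearly independent in all cases. The kernel of the quotient map is then a graded ideal which meets the Cartan subalgebra trivially, so it is zero. This proves (2). Part (4) follows, since such a $\gamma$ can only be a real root of $\fk_c$.
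\end{pf}

Let $a\in\fa$ be a nonzero weight vector. Then $[a^*,a]$ is a nonzero scalar. By taking traces, $a$ has nonzero degree. If the degree is positive, evaluation on $V_\varpi$ shows that $[a^*,a]>0$ and $aV_\varpi\neq0$. In particular, $\fa$ has finitely many weights of each degree. Note also that a root vector commuting with all $\fk_c$ lies in $\fa$.

\subsection{The centralizer of the root vectors}\label{s:cent}

\begin{lem}
A symmetry $z\in\fp_\alpha$ which commutes with all root vectors is a scalar.
\end{lem}

\begin{pf}
Let $Z$ be the span of all such $z$. It is stable under $*$ and under brackets with symmetries which are weight vectors. Elements of $Z\cap\ft$ commute with $Y$, so they are scalars.

Now let $z\neq0$ have weight $\alpha\neq0$. Then $\alpha$ is not a root, so $t_\alpha=0$ and $z$ commutes with $\h$. Let $J=J(t_\mu)$ with $J^*=\pm J$, and put $q=[J,z]$. This lifts zero, so $q\in\fp_\alpha$, and likewise $[J,q]\in\fp_\alpha$. We claim that $q\in Z$, and may assume $q\neq0$.

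The brackets $[q,z^*]$ and $[[J,q],z^*]$ lie in $Z\cap\ft=\C$. Applying $\ad J$ to the first one shows that $[q,q^*]$ is a scalar. It is nonzero, so $q$ has nonzero degree. Passing to adjoints, we may assume that the degree is positive.

If $i\in c$ and $[q,e_i]\neq0$, then $\alpha_i+\alpha$ is a root of $\fk_c$ which agrees with $\alpha_i$ on $\h$. This is impossible, and the same holds for $f_i$. So $q$ and $q^*$ commute with all $\fk_c$, and preserve $\fa$.

For the Hermitian form $\langle a,b\rangle=[a^*,b]$ on $\fa$, the operators $\ad q$ and $\ad q^*$ are adjoint, and they commute. Hence $[q,a]$ and $[q^*,a]$ have the same norm. Suppose that $a$ is a weight vector of least positive degree with $[q,a]\neq0$. Then $b=[q^*,a]$ has positive norm, so its degree is positive, and smaller than that of $a$. But $\langle a,[q,b]\rangle=\langle b,b\rangle\neq0$, a contradiction. Thus $q$, and then $q^*$, commute with all elements of $\fa$ of positive degree. Taking adjoints proves the claim.

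So $Z$ is stable under all $\ad J(h)$. Its commutant is stable too, and therefore contains $Y$. Proposition \ref{s:irr} gives $Z=\C$.
\end{pf}

\section{Currents}\label{sec:curr}

\subsection{The operators $T(h)$}
Let $r^-=\sum_{\beta>0}r_{-\beta,\beta}$. Writing $r_{-\beta,\beta}=\sum_aq_{\beta,a}\ten p_{\beta,a}$, set
\[
K(h)=\sum_{\beta>0}\beta(h)\sum_aq_{\beta,a}\,p_{\beta,a},\qquad T(h)=J(h)-\tfrac12K(h).
\]
Like $J(h)$, the operator $T(h)$ has weight zero and is defined up to an element of $\ft$.

An \emph{expression} is a noncommutative polynomial in symmetries $p$, lifts $J$ of specified elements $x$, and operators $T(h)$. We attach to each expression $y$ an element $\Delta(y)\in E(V\ten V)[s_1,s_2]$, multiplicatively, by
\begin{align*}
\Delta(p)&=\square p,\\
\Delta(J)&=\square J+s_1\,x\ten1+s_2\,1\ten x+\tfrac12[x\ten1,r],\\
\Delta(T(h))&=\square T(h)+s_1\,h\ten1+s_2\,1\ten h+[h\ten1,r^-].
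\end{align*}
We do not claim that $\Delta(y)$ depends only on the operator defined by $y$. Let $\Delta^{\op}(y)$ be obtained by exchanging the tensor factors together with $s_1$ and $s_2$. Then
\begin{equation}\label{RD}
R(s)\Delta(y)=\Delta^{\op}(y)R(s)\qquad\text{at }(s_1,s_2)=(s,0).
\end{equation}
For lifts this is \eqref{lift}. For $T(h)$, subtract from both brackets in \eqref{lift} the operator $\frac12\sum\beta(h)\,\square q_{\beta,a}\,\square p_{\beta,a}$, which commutes with $R$.

We write $\Delta(y)_\beta$ for the component of $\Delta(y)$ whose first tensor factor has weight $\beta$.

\subsection{A criterion for symmetries}\label{s:crit}

\begin{lem}
Let $y$ be an expression of weight $\gamma$.
\begin{enumerate}
\item If $\Delta(y)-\square y$ is a scalar polynomial $g(s_1,s_2)$, then $g(s,0)=g(0,s)$ and $y$ is a symmetry.
\item Suppose that, for each $\beta$, one of $\Delta(y)_\beta$ and $\Delta(y)_{\gamma-\beta}$ is independent of $s_1,s_2$. Then $\Delta(y)|_{s_2=0}$ is independent of $s_1$, is invariant under the flip, and commutes with $R$.
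\item The operators $T(h)$ commute with each other.
\end{enumerate}
\end{lem}

\begin{pf}
Part (1) follows from \eqref{RD}, since $[R,\square y]=O(s^{-1})$.

For (2), let $n$ be the larger of the degrees in $s$ of the two polynomials $\Delta(y)$ and $\Delta^{\op}(y)$ in \eqref{RD}. Their coefficients of $s^n$ are equal, because $R(\infty)=1$. If $n>0$, each component of this coefficient vanishes on one of the two sides, which is absurd. So $n=0$, and (2) follows.

For $y=[T(h),T(h')]$, we have $\Delta(y)_0=\square y$ and $\Delta(y)_\beta=0$ for $\beta>0$. By (2), $y\in\ft$. So $y$ acts on each weight space by a scalar. Its trace there is zero, so $y=0$.
\end{pf}

\subsection{The currents of a real vertex}\label{s:curr}
Each computation below with raising operators has a counterpart for lowering operators, with the roles of the tensor factors exchanged. We only write out the former.

Let $e=e_i$ and $\alpha=\alpha_i$. By Lemma \ref{s:simple}(1), the first tensor factor has weight at most $0$ in $[r^-,\square e]$, and at least $\alpha$ in $[r^-_{21},\square e]$. Since $[r_{0,0},\square e]=e\ten t_\alpha+t_\alpha\ten e$ and $[r,\square e]=0$, we get
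\begin{equation}\label{re}
[r^-,\square e]=-t_\alpha\ten e.
\end{equation}
By the Jacobi identity,
\begin{equation}\label{De}
\Delta([T(h),e])=\square[T(h),e]+\alpha(h)\big(s_1\,e\ten1+s_2\,1\ten e+[e\ten1,r^-]\big).
\end{equation}

For a real vertex $i$, put $h_i=t_{\alpha_i}/b_{ii}$, choose $T_i=T(h_i)$, and define
\begin{equation}\label{xdef}
x^+_{i,n}=(\ad T_i)^ne_i,\qquad x^-_{i,n}=(-\ad T_i)^nf_i.
\end{equation}
Adding $ah_i$ to $T_i$ replaces $x^\pm_{i,1}$ by $x^\pm_{i,1}+ax^\pm_{i,0}$. We call this a \emph{shift} of the vertex $i$.

\begin{lem}
For any $T(h)$, there is a constant $k$ such that
\[
[T(h),x^\pm_{i,n}]=\pm\big(\alpha_i(h)\,x^\pm_{i,n+1}+k\,x^\pm_{i,n}\big)\qquad\text{for all }n.
\]
If $i\neq j$ lie in the same component, then $[x^+_{i,m},x^-_{j,n}]=0$.
\end{lem}

\begin{pf}
Let $T'=T(h)-\alpha_i(h)T_i$. By \eqref{De}, $[T',e_i]$ is a symmetry of weight $\alpha_i$, so it equals $ke_i$ for some $k$. Similarly $[T',f_i]$ is a multiple of $f_i$. It equals $-kf_i$, since $T'$ commutes with $[e_i,f_i]$. The first formula follows because $T'$ commutes with $T_i$.

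Choose $h$ with $\alpha_i(h)=1$ and $\alpha_j(h)=0$. By the first formula, $[x^+_{i,m},x^-_{j,n}]=0$ implies $[x^+_{i,m+1},x^-_{j,n}]=0$. The index $n$ is raised in the same way.
\end{pf}

\subsection{Decoupling the real components}\label{s:dec}
For a real component $c$, let $X_c$ be the closure of the algebra generated by the $x^\pm_{i,n}$ with $i\in c$. It is stable under all $\ad T(h)$.

The operator $K(h_i)$ only involves root vectors of $\fk_c$. Hence $X_c$ contains lifts $J(e_i)$ and $J(f_i)$ of $e_i$ and $f_i$, of weights $\pm\alpha_i$. It then contains the lift $[J(e_i),f_i]$ of $t_{\alpha_i}$, and so one choice of $T(h_i)$. By Lemma \ref{s:curr}, $X_c$ is the closure of the algebra generated by $\fk_c$ and the $J(e_i),J(f_i)$.

Let $C$ be the common commutant of the $X_c$, and put $\fa'=\fa\cap C$.

\begin{prop}
The algebras $X_c$ commute with each other. There is a decomposition $\fa=\fb\oplus\fa'$ with $\fb\subset\sum_cX_c$. The algebra $C$ is stable under all $\ad T(h)$ and $\ad J(h)$.
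\end{prop}

\begin{pf}
Let $x\in\{e_i,f_i\}$ and $y\in\{e_j,f_j\}$, with $i\in c$ and $j\in c'\neq c$. By Proposition \ref{s:g}(4), there are no symmetries of weight $\pm\alpha_i\pm\alpha_j$. So $[J(x),y]$ and $[x,J(y)]$, which lift zero, vanish. The legs of $[x\ten1,r]$ lie in $\fk_c$, and those of $[y\ten1,r]$ lie in $\fk_{c'}$. Hence $\Delta([J(x),J(y)])=\square[J(x),J(y)]$, and this bracket vanishes too. This proves the first assertion.

Fix $c$ and write $\fk=\fk_c$. Let $\fm\subset\fk\oplus X_c$ be the $\fk$--submodule generated by $0\oplus\fk$ and the pairs $(e_i,J(e_i))$, $(f_i,J(f_i))$. It projects onto $\fk$, and $J$ lifts $x$ for every $(x,J)\in\fm$. Put
\[
\fb_c=\{a\in\fa:(0,a)\in\fm\}.
\]
If $(0,J)\in\fm$ has nonzero weight, then $J$ is a root vector commuting with the other $\fk_{c'}$. So $J\in\fk+\fb_c$.

Let $a\in\fa$ have weight $\beta$ and commute with $\fb_c$. We show that it commutes with $X_c$. The map $\rho(x,J)=[J,a]$ on $\fm$ is $\fk$--linear. It sends the generators to zero or to symmetries of weight $\beta\pm\alpha_i$, so its image lies in $\fk$.

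If $c$ is of finite type, these weights are not roots, and $\rho=0$. Let $c$ be affine. The centre of $\fk$ is $\C t_\delta=\C$. We claim that $\rho$ kills every weight vector $(x,J)$ with $x\in\C$. For nonzero weight, this holds because $J\in\fk+\fb_c$. For weight zero, $J\in\ft$, so $[J,a]\in\C a\cap\fk=0$. Thus $\rho$ factors through $\fk/\C$. The only graded ideals of $\fk$ are $0$, $\C$ and $\fk$ \cite[Prop.~1.7]{K2}. None of them is a shifted copy of the graded--simple module $\fk/\C$. So $\rho=0$ again.

The space $\fb=\sum_c\fb_c$ is $*$--stable and spanned by weight vectors. By definiteness, its centralizer in $\fa$ is a complement to it. We have shown that this centralizer is $\fa'$.

Finally, $C$ is stable under $\ad T(h)$ because the $X_c$ are. The terms of $K(h)$ which come from $\fa'$ lie in $C$, and the other terms commute with $C$. So $C$ is stable under $\ad J(h)$.
\end{pf}

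\section{The Heisenberg part}\label{sec:heis}

In this section we split $\fa'$ into blocks which will give the factors of type \ref{S4}. The letters $a,b,c,d$ denote weight vectors of $\fa'$. If $a$ has weight $\beta$, then $t_\beta$ is the nonzero scalar $\ell_a=\ell_\beta=(\beta|\varpi)$. We set $(a,b)=0$ unless the weights are opposite, so that $[a,b]=\ell_a(a,b)$.

Fix $W=J(t_\varpi)$ with $W^*=\pm W$, and put $T=W-\frac12K(t_\varpi)$. The operator $J_a=[W,a]/\ell_a$ lies in $C$ and lifts $a$. We have $[T,a]\in\ell_aJ_a+\C a$, and
\begin{equation}\label{DJa}
\Delta(J_a)=\square J_a+\big(s_1-\tfrac12\ell_a\big)\,a\ten1+\big(s_2+\tfrac12\ell_a\big)\,1\ten a.
\end{equation}

\subsection{A commutative product}\label{s:prod}
The operator $[J_a,b]$ lifts a scalar, so it is a symmetry, and it lies in $C$. If $\ell_a+\ell_b\neq0$, it therefore lies in $\fa'$.

If $\ell_a+\ell_b=0$, it is a scalar. Indeed, $[[[W,a],b],c]$ is symmetric in $a,b,c$, and one of $\ell_a+\ell_c$ and $\ell_b+\ell_c$ is nonzero. So this triple bracket is a scalar. Its weight is nonzero, so it vanishes, and Lemma \ref{s:cent} applies.

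We may thus define $ab\in\fa'$ by
\[
[J_a,b]\equiv\ell_b\,ab\pmod\C,
\]
with $ab=0$ when $\ell_a+\ell_b=0$. This product is commutative, and $(ab)^*=\pm a^*b^*$. The form $(ab,c)$ is symmetric in $a,b,c$, being $-(\ell_a\ell_b\ell_c)^{-1}[[[W,a],b],c]$.

\begin{lem}
There is a symmetric four--linear form $F$ on $\fa'$ such that $F(a,b,c,d)=(ab,cd)$ whenever $\ell_a+\ell_b\neq0$. If $a$ and $b$ have opposite weights, then $[J_a,J_b]\in\ft$, and for $c,d$ of weights $\gamma,-\gamma$ we have
\begin{equation}\label{gam}
\gamma([J_a,J_b])\,(c,d)=-2\ell_a\ell_c\,F(a,b,c,d).
\end{equation}
\end{lem}

\begin{pf}
Let $y=[J_a,J_b]-(\ell_b-\ell_a)J_{ab}$, where $J_0=0$. By \eqref{DJa}, modulo scalars,
\[
[\Delta(J_a),\Delta(J_b)]-\square[J_a,J_b]=(\ell_b-\ell_a)\big(\Delta(J_{ab})-\square J_{ab}\big).
\]
So $y$ is a symmetry by Lemma \ref{s:crit}(1).

Let the weights of $a,b,c,d$ add up to zero, and put
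\[
F_1=(bc,ad),\qquad F_2=(ac,bd),\qquad F_3=(ab,cd).
\]
The definition of the product gives
\begin{equation}\label{ycd}
([y,c],d)=\ell_c\big((\ell_b+\ell_c)F_1-(\ell_a+\ell_c)F_2-(\ell_b-\ell_a)F_3\big).
\end{equation}
If $\ell_a+\ell_b\neq0$, then $y\in\fa'$ and the left side is zero. If also $\ell_a+\ell_c\neq0$, we may exchange $b$ and $c$, which gives
\[
(\ell_b+\ell_c)F_1-(\ell_a+\ell_b)F_3-(\ell_c-\ell_a)F_2=0.
\]
Subtracting, we find $2\ell_a(F_3-F_2)=0$. So all ways of pairing $a,b,c,d$ in which the pairs have nonzero $\ell$ give the same value. There is at least one such way, since $\ell_a\neq0$. This defines $F$.

If $a$ and $b$ have opposite weights, then $y=[J_a,J_b]\in\ft$, and \eqref{ycd} becomes \eqref{gam}.
\end{pf}

\subsection{Chains}\label{s:chain}
By \eqref{gam} and the symmetry of $F$, there are numbers $\kappa(\beta,\gamma)$, indexed by pairs of weights of $\fa'$, such that
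\[
F(a,b,c,d)=\kappa(\beta,\gamma)\,(a,b)(c,d)
\]
for $a,b,c,d$ of weights $\beta,-\beta,\gamma,-\gamma$. The function $\kappa$ is symmetric, and even in each variable. By \eqref{gam}, $\gamma\mapsto\ell_\gamma\kappa(\beta,\gamma)$ is the restriction of an additive function on $P$. If $\ell_\beta+\ell_\gamma\neq0$, the choice $b=a^*$, $d=c^*$ shows that, for nonzero $a$ and $c$,
\begin{equation}\label{link}
ac\neq0\iff\kappa(\beta,\gamma)\neq0.
\end{equation}

\begin{prop}
There is a decomposition $\fa'=\fa^0\oplus\bigoplus_\delta\fa^\delta$ into $*$--stable blocks with disjoint sets of weights, with the following properties.
\begin{enumerate}
\item Products of elements of different blocks vanish, and so do products within $\fa^0$.
\item $\fa^\delta$ has the weights $n\delta$, $n\neq0$, each with multiplicity one, where $\delta>0$. The product of nonzero elements of weights $m\delta$ and $n\delta$ is nonzero if $m+n\neq0$.
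\item There is an additive function $\vartheta$ on $P$ such that $\vartheta(\delta)\neq0$ and $\vartheta$ vanishes on the weights of all blocks other than $\fa^\delta$.
\end{enumerate}
\end{prop}

We call the $\fa^\delta$ \emph{chains}, and $\fa^0$ the \emph{free block}.

\begin{pf}
Let $c_1,c_2,c_3$ have weights $\gamma_1,\gamma_2,\gamma_3$ and satisfy $(c_1c_2,c_3)\neq0$. We claim that $\kappa(\beta,\gamma_k)$ is independent of $k$, for every $\beta$.

The numbers $\ell_k=\ell_{\gamma_k}$ are nonzero with sum zero, so we may assume $\ell_1\neq\ell_3$. Take $a,b$ of weights $\pm\beta$ with $(a,b)=1$. After exchanging them if necessary, both $\ell_a+\ell_1$ and $\ell_b+\ell_3$ are nonzero. By Lemma \ref{s:prod},
\[
F(a,b,c_1,c_2c_3)=(ac_1,b(c_2c_3))=((ac_1)b,c_2c_3)=((ac_1)c_2,bc_3).
\]
The last expression is unchanged when $(a,c_1)$ is exchanged with $(b,c_3)$. Hence $\kappa(\beta,\gamma_1)=\kappa(\beta,\gamma_3)$. Since $\sum_k\ell_k\kappa(\beta,\gamma_k)=0$, the claim follows.

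Suppose that $\kappa(\beta,\gamma)\neq0$. One of $\ell_\beta\pm\ell_\gamma$ is nonzero, so \eqref{link} and the claim give $\kappa(\cdot,\beta)=\kappa(\cdot,\gamma)$. Let $\fa^0$ be the sum of the weight spaces with $\kappa(\cdot,\beta)=0$. On the remaining weights, $\kappa\neq0$ is an equivalence relation.

Let $S$ be a class and $\beta\in S$. Since $\kappa(\beta,\beta)\neq0$, the symmetry of $F$ gives $(a,b)(c,d)=(c,b)(a,d)$ for $a,c$ of weight $\beta$. So this weight space is one--dimensional.

The class $S$ is closed under negation. By \eqref{link} and the claim, it contains every sum of two of its elements which has nonzero $\ell$. If a sum of $n\geqslant2$ elements of $S$ has nonzero $\ell$, then so has some subsum of $n-1$ of them. By induction, $S$ consists of all elements with nonzero $\ell$ in the group $\Gamma$ which it generates.

If $0\neq\eta\in\Gamma$ had degree zero, then $\beta+k\eta\in S$ for all but at most one $k\in\Z$. This is impossible, as $\fa$ has finitely many weights of each degree. So the degree is injective on $\Gamma$, and $\Gamma=\Z\delta$. The proposition follows, with $\vartheta$ extending $\gamma\mapsto\ell_\gamma\kappa(\delta,\gamma)$.
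\end{pf}

\subsection{Decoupling the blocks}\label{s:blocks}
Write $a^{(k)}=(\ad T)^ka$. These operators lie in $C$.

\begin{prop}
If $a$ and $b$ lie in different blocks, then $[a^{(k)},b^{(l)}]=0$. If both lie in $\fa^0$, then $[a^{(k)},b^{(l)}]$ is a scalar.
\end{prop}

\begin{pf}
Since $\ad T$ is a derivation, it suffices to treat $l=0$. We use induction on $k$, the cases $k\leqslant1$ being known. Put $y=[a^{(k)},b]$.

For the first assertion, we may assume that $a\in\fa^\delta$, of weight $m\delta$. Let $\beta$ be the weight of $b$. Let $A$ be the algebra generated by the $a'^{(j)}$ with $a'\in\fa^\delta$ and $j<k$. By induction, $A$ commutes with all $\fk_c$, with $\fb$, and with the other blocks. So only the terms of $r^-$ which come from $\fa^\delta$ contribute to $\Delta(a^{(k)})$, and $\Delta(a^{(k)})-\square a^{(k)}$ has coefficients in the closure of $A\ten A$. Hence $\Delta(y)=\square y$. Thus $y$ is a symmetry in $C$, of weight $\eta=m\delta+\beta\neq0$.

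If $\ell_\eta\neq0$, then $y\in\fa'$. But $\vartheta(\eta)\neq0$ and $\eta\notin\Z\delta$, so $y=0$.

If $\ell_\eta=0$, then $\ad y$ preserves $\fa'$. Suppose that $[y,c]\neq0$, with $c$ of weight $\gamma$. Since $\vartheta(\eta)\neq0$ and $\eta\notin\Z\delta$, exactly one of $\gamma$ and $\gamma+\eta$ lies in $\Z\delta$. Applying $\vartheta$, we get $\gamma=-\beta$ or $\gamma=-m\delta$. For $\gamma=-\beta$, we have $[y,c]=[[a^{(k)},c],b]$. This vanishes by the previous case, since $\ell_{m\delta-\beta}\neq0$. For $\gamma=-m\delta$, the element $[y,c]$ has weight $\beta$. By the Jacobi identity and the case $\gamma=-\beta$, it commutes with its adjoint, so it vanishes too. Thus $y$ commutes with all root vectors, and $y=0$ by Lemma \ref{s:cent}.

Now let $a,b\in\fa^0$. By induction, $\Delta(a^{(k)})-\square a^{(k)}$ is a combination of terms $a'^{(j)}\ten1$ and $1\ten a'^{(j)}$, with $a'\in\fa^0$ and $j<k$. So $\Delta(y)-\square y$ is a scalar, and $y$ is a symmetry. Moreover, $y=-[a^{(k-1)},b^{(1)}]$, and both factors have scalar brackets with $\fa^0$. Thus $y$ commutes with all root vectors, and is a scalar by Lemma \ref{s:cent}.
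\end{pf}

\section{The Yangian relations}\label{sec:rel}

We now change the vertex set. We keep the real vertices, and add one vertex for each chain and one for each member of a suitable basis of the positive part of $\fa^0$. Each new vertex is a component by itself.

A new vertex $i$ comes with $e_i\in\fa'$ of weight $\alpha_i>0$, and with $f_i=\pm e_i^*$ such that $(e_i,f_i)=1$. For a chain, $\alpha_i=\delta$. We put $h_i=t_\varpi/\ell_{\alpha_i}$ and $T_i=T/\ell_{\alpha_i}$, and define currents by \eqref{xdef}. Currents of different components commute. This follows from Propositions \ref{s:dec} and \ref{s:blocks}, except within the free block, which is treated in Section \ref{s:free}. For every vertex, set
\[
\xi_{i,n}=[x^+_{i,n},x^-_{i,0}].
\]

\subsection{Cartan currents}\label{s:cartan}

\begin{lem}
Let $i$ be a real vertex or the vertex of a chain. Then $[T_i,\xi_{i,n}]=0$ and $[x^+_{i,m},x^-_{i,n}]=\xi_{i,m+n}$. If $i$ is real, then $\xi_{i,1}-\frac12\xi_{i,0}^2-b_{ii}T_i\in\ft$.
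\end{lem}

\begin{pf}
We drop the index $i$. For $y=x^+$ or $\xi$, write $y_n(s)=\sum_k\binom nks^{n-k}y_k$. Let $Q_+$ be the free monoid generated by the $\alpha_j$ with $j$ in the component of $i$. The nonzero components $\Delta(x^+_n)_\beta$ have $\beta\in\alpha-Q_+$.

Assume that $[T_i,\xi_k]=0$ for $k<n$. Applying $\ad\Delta(T_i)$ repeatedly, we find
\begin{equation}\label{Dx}
\begin{aligned}
\Delta(x^+_n)_\alpha&=x^+_n(s_1)\ten1,\\
\Delta(x^+_n)_0&=1\ten x^+_n(s_2)+\sum_{k<n}\xi_k(s_1)\ten x^+_{n-1-k}(s_2).
\end{aligned}
\end{equation}
The sum arises from $-[f\ten e,x^+_k(s_1)\ten1]=\xi_k(s_1)\ten e$. Consequently $\Delta(\xi_n)_\alpha=0$, and
\begin{equation}\label{Dxi}
\Delta(\xi_n)_0=\xi_n(s_1)\ten1+1\ten\xi_n(s_2)+\sum_{k<n}\xi_k(s_1)\ten\xi_{n-1-k}(s_2).
\end{equation}
So $y=[T_i,\xi_n]$ satisfies $\Delta(y)_\alpha=0$ and $\Delta(y)_0=\square y$. If $\beta$ and $-\beta$ both lie in $\alpha-Q_+$, then $\beta\in\{0,\pm\alpha\}$. By Lemma \ref{s:crit}(2), $y\in\ft$. Taking traces gives $y=0$.

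The second assertion follows by induction on $m+n$ from
\[
[T_i,[x^+_m,x^-_n]]=[x^+_{m+1},x^-_n]-[x^+_m,x^-_{n+1}].
\]
For the last one, \eqref{Dxi} shows that $y=\xi_1-\frac12\xi_0^2-b_{ii}T_i$ also satisfies $\Delta(y)_\alpha=0$ and $\Delta(y)_0=\square y$.
\end{pf}

By Lemma \ref{s:curr}, it follows that $\xi_{i,n}$ commutes with $T_j$ for all $j$ in the component of $i$.

\subsection{The free block}\label{s:free}

\begin{lem}
The positive part of $\fa^0$ has an orthogonal basis $\{e_i\}$ of weight vectors such that $[x^+_{i,m},x^-_{j,n}]=\delta_{ij}\xi_{i,m+n}$, the $\xi_{i,n}$ are scalars, and $[x^\pm_{i,m},x^\pm_{j,n}]=0$.
\end{lem}

\begin{pf}
By Proposition \ref{s:blocks}, all these brackets are scalars. They vanish unless the two weights are opposite. So we fix a weight $\beta>0$, and start from any normalized orthogonal basis of that weight space. The scalar $[x^+_{i,m},x^-_{j,n}]$ commutes with $T$, so it depends only on $i$, $j$ and $m+n$. Call it $\Psi_{ij,m+n}$, and form the matrix $\Psi(u)=1+\sum_n\Psi_nu^{-n-1}$. We must diagonalize $\Psi(u)$ by a constant unitary matrix.

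The computation of \eqref{Dx} and \eqref{Dxi} applies, with matrix products in the sums and with no other components. It gives $\Delta(\Psi(u))=\Psi(u-s_1)\Psi(u-s_2)$. By Lemma \ref{s:crit}(1), the matrices $\Psi_n$ commute with each other.

Let $v\in V_\varpi$ be a unit eigenvector of $T$, with eigenvalue $\tau$. On the span of the vectors $x^-_{j,n}v$, let $A=(\tau-T)/\ell_\beta$. Let $B$ send the $j$--th coordinate vector to $f_jv$, and let $\epsilon$ be the sign with $f_j=\epsilon e_j^*$. Then
\[
\Psi(u)=1+\epsilon B^*(u-A)^{-1}B.
\]
If $R$ is Hermitian, then so are $T$, $A$ and all $\Psi_n$.

If $R$ is unitary, then $T+T^*=-K(t_\varpi)$. So $\tau$ is imaginary and $A+A^*=\epsilon BB^*$. Hence
\[
\Psi(u)^{-1}=1-\epsilon B^*(u-A+\epsilon BB^*)^{-1}B=\Psi(-\bar u)^*,
\]
and $\Psi(u)$ is unitary for imaginary $u$. In both cases we have a commuting family of normal matrices.
\end{pf}

Thus each free vertex satisfies \eqref{rel} with $\varphi=1$, which is of type \ref{S4}.

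\subsection{The structure functions}\label{s:phi}

\begin{prop}
After suitable shifts, the currents of each real component satisfy \eqref{rel} for a datum of type \ref{S1}, \ref{S2} or \ref{S3}. Those of each chain satisfy \eqref{rel} for a datum of type \ref{S4} with $\veps_1\veps_2\veps_3\neq0$.
\end{prop}

\begin{pf}
We omit the superscript $+$. For $i,j$ in the same component, we will find monic polynomials $F,G$ such that
\begin{equation}\label{quad}
F(\sigma_1-\sigma_2)\,x_{i,0}x_{j,0}=G(\sigma_1-\sigma_2)\,x_{j,0}x_{i,0}.
\end{equation}
Here $\sigma_1$ raises the mode of the factor $x_i$, and $\sigma_2$ that of the factor $x_j$. Consider
\[
\Theta(u)=\xi_i(u)\cdot F(u-\sigma)x_{j,0}-G(u-\sigma)x_{j,0}\cdot\xi_i(u).
\]
The bracket of \eqref{quad} with $x^-_{i,n}$ says that the coefficient of $u^{-n-1}$ in $\Theta(u)$ vanishes. (For $i=j$, it gives twice this coefficient.) In each case we also check that the polynomial part of $\Theta(u)$ vanishes. Applying powers of $\ad T_j$, we then obtain the last relation of \eqref{rel} for $x^+$, with $\varphi_{ij}=G/F$.

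\smallskip\noindent\emph{Real vertices.}
By \eqref{re},
\[
\big[[e_i\ten1,r^-],\square e_j\big]=\big[[e_i,e_j]\ten1,r^-\big]+b_{ij}\,e_i\ten e_j.
\]
Together with \eqref{De}, this shows that
\[
p_{ij}=[x_{i,1},x_{j,0}]-[x_{i,0},x_{j,1}]-\tfrac12b_{ij}(e_ie_j+e_je_i)
\]
satisfies $\Delta(p_{ij})=\square p_{ij}$. So $p_{ij}=p_{ji}$ is a symmetry of weight $\alpha_i+\alpha_j$.

Leave aside the case $i\neq j$ in type $\mathsf{A}_1^{(1)}$. Then Proposition \ref{s:g}(4) gives $p_{ij}=m_{ij}[e_i,e_j]$, where $m_{ij}=-m_{ji}$, and $m_{ij}=0$ unless $i$ and $j$ are joined. This is \eqref{quad} with
\[
F(t)=t-m_{ij}-\tfrac12b_{ij},\qquad G(t)=t-m_{ij}+\tfrac12b_{ij}.
\]
The polynomial part of $\Theta$ is $[\xi_{i,0},e_j]-b_{ij}e_j=0$.

Shifting the vertices by $a_i$ adds $a_i-a_j$ to $m_{ij}$. If the diagram is a tree, we can make all $m_{ij}$ zero. Otherwise it is a cycle, and we can make all $m_{i,i+1}$ equal. This gives \ref{S1} and \ref{S2}.

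\smallskip\noindent\emph{Type $\mathsf{A}_1^{(1)}$.}
Here $b_{00}=-b_{01}=2\hbar$, and $p_{01}$ is a root vector of weight $\delta$. So $p_{01}=m[e_0,e_1]+H$, where $H$ is a symmetry commuting with $\fk_c$. After a shift, $m=0$.

Let $\sfT_0=\xi_{0,1}-\frac12\xi_{0,0}^2$. Bracketing $p_{00}=0$ and $p_{01}=H$ with $f_0$, and applying $\ad T_j$, we get $[\sfT_0,x_{j,n}]=b_{0j}x_{j,n+1}$. Hence
\[
2\hbar\,(\sigma_1-\sigma_2)\,p_{01}=[\sfT_0,H]=[[x_{0,1},H],f_0].
\]
Now $[x_{0,1},H]=[J(e_0),H]$ is a symmetry of weight $\alpha_0+\delta$, so it lies in $\fk_c$. Therefore $(\sigma_1-\sigma_2)p_{01}=k[e_0,e_1]$ for a constant $k$. This is \eqref{quad} with
\[
F(t)=t^2+\hbar t-k,\qquad G(t)=F(-t),
\]
for both orders of the two vertices.

In this case $\Theta(u)=(u-\sigma)\Theta_1(u)-k[\xi_i(u),e_j]$, where $\Theta_1$ is the series attached to the polynomials $t+\hbar$ and $t-\hbar$. Since
\[
\Theta_1(u)=\sum_n[H,x^-_{i,n}]u^{-n-1}=O(u^{-2}),
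\]
the polynomial part of $\Theta$ vanishes. This gives \ref{S3}.

\smallskip\noindent\emph{Chains.}
Here $x_1\in J_e+\C e$ and $x_1^-\in J_f+\C f$. So $\xi_0$ and $\xi_1$ are scalars, and $\xi_2=[x_1,x_1^-]\in\ft$. Write $[\xi_2,e]=2k_3e$. By \eqref{gam}, $k_3\neq0$.

Let $y=[x_3,x_0]-3[x_2,x_1]$. It is unchanged when each $x_n$ is replaced by $x_n(s)$. By \eqref{Dx}, the two highest components of $\Delta(y)$ are
\[
\Delta(y)_{2\delta}=y\ten1,\qquad\Delta(y)_\delta=2k_3\,e\ten e.
\]
By Lemma \ref{s:crit}(2), $\Delta(y)|_{s_2=0}=\square y+2k_3\,e\ten e$, and $y-k_3e^2$ is a symmetry. It lies in $C$ and has weight $2\delta$. By Proposition \ref{s:chain}, it equals $-k_2[x_1,x_0]$ for some $k_2$. This is \eqref{quad} with
\[
F(t)=t^3+k_2t-k_3,\qquad G(t)=t^3+k_2t+k_3.
\]
The polynomial part of $\Theta$ is $[\xi_2,e]-2k_3e=0$. This gives \ref{S4}.

\smallskip\noindent\emph{Conclusion.}
The same arguments for lowering operators show that conjugation by $\xi_i(u)$ acts on the $x^-_{j,n}$ as $\varphi'_{ij}(u-\sigma)^{-1}$, for some series $\varphi'_{ij}$. It then acts on the $\xi_{j,n}$ as $(\varphi_{ij}/\varphi'_{ij})(u-\sigma)$. But it fixes $\xi_{j,0}$, which is a nonzero element of $\ft$. Looking at the first nonzero coefficient of $\varphi_{ij}/\varphi'_{ij}-1$, we conclude that $\varphi'_{ij}=\varphi_{ij}$. It follows that all $\xi_{i,m}$ and $\xi_{j,n}$ commute.
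\end{pf}

\subsection{The module $V$}\label{s:mod}

\begin{prop}
The space $V$ is a simple highest--weight module for the currents of all vertices, with rational highest weight. The quadratic and Serre relations hold on $V$.
\end{prop}

\begin{pf}
Let $X$ be the closure of the algebra generated by all currents. It contains all root vectors, by Propositions \ref{s:dec} and \ref{s:chain}(2), and hence all $K(h)$. It is stable under $\ad T$ and $\ad\ft$, and contains a choice of $T(h_i)$ for each real $i$. So it is stable under all $\ad J(h)$. If $w\neq0$ is a weight vector, then $Xw$ is a graded $Y$--submodule, and so $Xw=V$ by Proposition \ref{s:irr}.

By \eqref{rel}, any product of currents is a combination of ordered products, with the $x^-$ on the left and the $x^+$ on the right. Thus $V_\varpi$ is simple over the commutative algebra generated by the $\xi_{i,n}$, and $V_\varpi=\C v$. For the same reason, $V$ is generated from $v$ by the $x^-$, and every vector killed by all $x^+$ is a multiple of $v$. Hence $V$ is simple. If $T_iv=\tau_iv$, then $\psi_i(u)v=v+e_i(u-\tau_i+T_i)^{-1}f_iv$, so $\psi_i$ is rational.

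The quadratic relations are \eqref{quad} with arbitrary modes, and their analogues for $x^-$. By \eqref{rel}, the difference of the two sides commutes with all currents of the opposite sign. In the case of $x^+$, it kills $v$, and so is zero. In the case of $x^-$, we use descending induction on weights: it sends each weight vector to a vector of weight less than $\varpi$ which is killed by all $x^+$, hence to zero.

For the Serre relations we argue as in \cite{Lv}. They hold for the lowest modes: these are the Serre relations of $\fk_c$, and $[x^\pm_0,[x^\pm_0,x^\pm_1]]=0$ for a chain. Each Serre relation is symmetric in its factors $x^\pm_i$. The coefficients of $\log\xi_i(u)$ act on $x^\pm_i$ by polynomials in $\sigma$ of every degree. By Lemma \ref{s:curr}, the mode of a factor $x^\pm_j$ with $j\neq i$ can be raised separately. Power sums generate the symmetric polynomials, so the relations hold for all modes. For free vertices they are trivial.
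\end{pf}

\section{Proof of Theorem \ref{s:main}}\label{sec:end}

\subsection{The tensor factors}
Let $c$ now range over all components, and let $V_c\subset V$ be generated from $v$ by the currents of $c$. By Proposition \ref{s:mod}, $V_c=L(\varphi^c,\psi^c)$ is a module over the Yangian, and $V\cong\bigotimes_cV_c$. Define $f(s)$ by $R(s)(v\ten v)=f(s)\,v\ten v$, and put $\sfR=f^{-1}R$. From now on $(s_1,s_2)=(s,0)$.

Write $\Delta(\sfT_i)$ for the bracket on the left of \eqref{inter}. Suppose that $c$ is real. By Lemma \ref{s:cartan}, $\sfT_i$ is a choice of $T(\sfh_i)$. So \eqref{RD} shows that $\sfR$ satisfies \eqref{inter} on $V\ten V$. Let $\mathcal{F}_c$ be the algebra of expressions in the $e_i$, $f_i$ and $\sfT_i$ with $i\in c$.

Suppose that $c=\{i\}$ is of type \ref{S4}. Then $h_i$ and $T_i$ act on $V_c$ as $\sfh$ and $\sfT$, up to additive constants, and $r^-$ acts on $V_c\ten V_c$ as $\sfr^-$. So $\Delta(T_i)$ and $\Delta^{\op}(T_i)$ restrict to the two brackets in \eqref{inter}, up to a common scalar. Let $\mathcal{F}_c$ be the algebra of expressions generated by the currents \eqref{xdef}.

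In both cases, for $y\in\mathcal{F}_c$, the operators $\Delta(y)$ and $\Delta^{\op}(y)$ act only on the factor $V_c\ten V_c$ of $V\ten V$.

\subsection{Cyclicity}\label{s:cyc}

\begin{lem}
The vectors $\Delta(y)(v\ten v)$, $y\in\mathcal{F}_c$, span $V_c\ten V_c$ over $\C(s)$.
\end{lem}

\begin{pf}
Their span $M$ is graded by total weight, and is stable under all $\square x^\pm_{i,0}$ and $\Delta(\sfT_i)$. Let $M_\infty\subset V_c\ten V_c$ be the space of values at $s=\infty$ of those elements of $M$ which are regular there. It has the same dimension as $M$ in each weight, and it contains $v\ten v$.

Applying $s^{-1}\Delta(\sfT_i)$ shows that $M_\infty$ is stable under $\sfh_i\ten1$. It is therefore stable under $x^\pm_{i,0}\ten1$ and $1\ten x^\pm_{i,0}$ separately.

Let $w=w_0+w_1s^{-1}+\cdots\in M$, with $(\sfh_i\ten1)w_0=kw_0$. The vector $(\Delta(\sfT_i)-ks)w$ is regular at infinity, with value
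\[
\square\sfT_i\,w_0+[\sfh_i\ten1,\sfr^-]w_0+(\sfh_i\ten1-k)w_1.
\]
Its projection to the $k$--eigenspace of $\sfh_i\ten1$ is $\square\sfT_i\,w_0$. So $M_\infty$ is stable under $\square\sfT_i$. Taking brackets, it is stable under all $x^\pm_{i,n}\ten1$ and $1\ten x^\pm_{i,n}$. Hence $M_\infty=V_c\ten V_c$.
\end{pf}

\subsection{End of the proof}
By \eqref{RD}, for any finite family of elements $y_c\in\mathcal{F}_c$,
\[
\sfR(s)\prod_c\Delta(y_c)\,(v\ten v)=\prod_c\Delta^{\op}(y_c)\,(v\ten v).
\]
Take a single $c$. By Lemma \ref{s:cyc}, $\sfR(s)$ preserves $V_c\ten V_c$, and its restriction $\sfR_c(s)$ has rational entries. This restriction is an $R$--matrix of $V_c$. Any other $R$--matrix of $V_c$ satisfies the same formula, so it equals $\sfR_c(s)$. For several $c$, the formula says that $\sfR=\bigotimes_c\sfR_c$. This proves Theorem \ref{s:main}.

Finally, flip the tensor factors in \eqref{inter} and replace $s$ by $-s$. Since $\sfR_c$ commutes with $\square\sfh_i$, the series $(\sfR_c)_{21}(-s)^{-1}$ is again an $R$--matrix of $V_c$. By uniqueness it equals $\sfR_c(s)$, which proves Corollary \ref{s:main}.\qed

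\end{document}
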